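# The maximal number of nodes on a surface in P³

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct complex surfaces of every degree d in P³ with (7/16)d³ + O(d²) nodes. This improves Chmutov's constant 5/12 of 1992 and closes three quarters of the gap to Miyaoka's upper bound 4/9. In characteristic 2 we solve the problem in every degree: a normal surface has at most ⌈(d−1)³/2⌉ singular points, the bound is attained, and we classify the extremal surfaces. In every odd characteristic we show that the maximum is asymptotic to d³/2.

## 1. Introduction

Let K be an algebraically closed field of characteristic p, with K = ℂ if p = 0. A *node* is a double point whose projectivized tangent cone is a smooth conic. A surface is *nodal* if all its singular points are nodes.

Let μ_p(d) be the maximal number of nodes on a nodal surface of degree d in P³. Let s_p(d) be the maximal number of singular points on a normal surface of degree d in P³. Intersecting the surface with two general polars gives the classical bound

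$$\mu_p(d)\le s_p(d)\le \tfrac12\,d(d-1)^2. \tag{1}$$

### Previous results

Over ℂ the value μ₀(d) is known only for d ≤ 6; see [C2]. Miyaoka [Mi] proved μ₀(d) ≤ (4/9)d(d−1)² for d ≥ 4. Put

$$a=\lfloor d/2\rfloor,\qquad b=\lfloor (d-1)/2\rfloor .$$

The best general lower bound is

$$\mu_0(d)\ \ge\ \mathrm{Ch}(d):=\binom d2a+\Big\lceil \frac{(d-1)(d-2)}3\Big\rceil b=\frac5{12}d^3+O(d^2).$$

It is due to Chmutov [Ch], with an improvement by b nodes due to Escudero [E1] when 3 divides d. Better examples are known in some degrees d ≤ 12, such as Barth's decic with 345 nodes and Sarti's surface of degree 12 with 600 nodes. See [E2] for references to the records as of 2026. Catanese [C2, Introduction] asks where in the interval [5/12, 4/9] the lower and upper limits of μ₀(d)/d³ lie, and whether μ₀(d) = s₀(d).

The problem of finding s_p(d) in arbitrary characteristic is posed in [C1]. Catanese and Schütt [CS] proved s₂(4) = μ₂(4) = 14. They also found one irreducible component, of dimension 24, of the variety of quartics with 14 nodes. I know of no earlier exact value for d ≥ 5 in characteristic 2, and no earlier determination of the asymptotics in any characteristic.

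### New results

**Theorem A.** For every d ≥ 2 there is a complex nodal surface of degree d in P³ with exactly

$$N(d)=\binom d2a+ab^2+\binom a3+2\binom b3=\frac7{16}d^3+O(d^2)$$

nodes. Hence

$$\frac{63}{144}=\frac7{16}\ \le\ \liminf\frac{\mu_0(d)}{d^3}\ \le\ \limsup\frac{\mu_0(d)}{d^3}\ \le\ \frac49=\frac{64}{144}.$$

The previous lower bound was 60/144. We have N(d) > Ch(d) for all d ≥ 10. This improves the records known to me for d = 11 and for all d ≥ 13.

| d | 11 | 13 | 14 | 15 | 16 | 17 | 18 |
|---|---|---|---|---|---|---|---|
| previous record | 425 | 732 | 949 | 1162 | 1450 | 1728 | 2105 |
| N(d) | 430 | 744 | 964 | 1183 | 1478 | 1768 | 2149 |

A surface {F = 0} is *strange* if the four partial derivatives of F are linearly dependent. In characteristic 2 this means that, in suitable coordinates, F is a polynomial in x₀², x₁, x₂, x₃.

**Theorem B.** In characteristic 2, for every d ≥ 1,

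$$\mu_2(d)=s_2(d)=\Big\lceil \frac{(d-1)^3}{2}\Big\rceil .$$

For d ≥ 3, a normal surface attains this number if and only if it is nodal and strange. These surfaces form one irreducible family, of dimension $2+\sum_{0\le j\le d/2}\binom{d-2j+2}{2}$.

The values are 0, 1, 4, 14, 32, 63, 108, 172, … . For d = 4 we obtain the bound of [CS] without K3 surfaces or genus one fibrations. We also see that the component found in [CS] is the only one.

**Theorem C.** Let p be an odd prime. For every d ≥ 3,

$$\mu_p(d)\ \ge\ \tfrac12\big(d-(p+2)\sqrt d-3\big)^3 .$$

If q is a power of p, then μ_p(q+1) ≥ q(q²+1)/2.

Together with (1), Theorems B and C give

$$\lim_{d\to\infty}\frac{\mu_p(d)}{d^3}=\lim_{d\to\infty}\frac{s_p(d)}{d^3}=\frac12\qquad\text{for every prime }p .$$

So Miyaoka's bound fails in all large degrees in every positive characteristic. Over ℂ, I do not determine the limit or prove that it exists.

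The three proofs are independent.

## 2. Characteristic zero: proof of Theorem A

Like Chmutov, we use functions with few critical values. He adds Chebyshev-type polynomials, which come from isogenies of tori. We use a rational function f coming from an isogeny of elliptic curves, as in the construction of Lattès maps. Our surface is

$$f(t_1)\,f(t_2)\,f(t_3)=1\qquad\text{in }\ \mathrm{Sym}^3\mathbf P^1=\mathbf P^3 .$$

About d³/4 of its nodes are of the kind found by B. Segre [Se] on surfaces ℓ₁⋯ℓ_d = G². Choosing the cube roots of unity as critical values produces about 3d³/16 more. Let ρ = exp(2πi/3).

**Lemma 2.1.** There is a rational function f of degree d such that:

- every critical point has ramification index 2, and every critical value lies in {∞, 1, ρ, ρ²};
- there are a critical points over ∞;
- the numbers of critical points over 1, ρ, ρ² are a, b, b in some order.

*Proof.* Let E be the elliptic curve y² = x³ − 1. The function x identifies E/±1 with P¹ and maps E[2] onto {∞, 1, ρ, ρ²}. Let φ: E′ → E be an isogeny with cyclic kernel of order d.

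If d is odd, φ maps E′[2] bijectively to E[2]. If d is even, φ(E′[2]) has order 2. In that case replace φ by φ + ε, where ε ∈ E[2] ∖ φ(E′[2]). Then E′[2] maps two-to-one onto two nonzero points of E[2].

In both cases φ is étale of degree d and commutes with −1. It therefore induces a map f: E′/±1 → E/±1 of degree d between projective lines.

Since ramification indices multiply, f is unramified outside the fibres over ∞, 1, ρ, ρ². In those fibres every point has index 2, except for the four images of E′[2], which have index 1. For odd d, each of the four fibres contains one of these exceptional points. For even d, two fibres over cube roots of unity contain two each. The counts follow. ∎

Write f = P/Q with coprime binary forms of degree d. The zeros of P are simple, since 0 is not a critical value. Let S ⊂ (P¹)³ be the surface defined by

$$G=P(t_1)P(t_2)P(t_3)-Q(t_1)Q(t_2)Q(t_3).$$

**Lemma 2.2.** The singular points of S are the following, and all of them are nodes:

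1. triples of critical points of f whose values are finite and have product 1;
2. triples in which two entries are zeros of f and the third is a double pole.

*Proof.* Let (t₁, t₂, t₃) ∈ S.

Suppose first that all f(tᵢ) lie in ℂ*. A local equation of S is f(t₁)f(t₂)f(t₃) − 1. Its differential vanishes exactly when all three tᵢ are critical points. In that case its quadratic part, in local coordinates uᵢ at tᵢ, is c₁u₁² + c₂u₂² + c₃u₃². Each cᵢ is nonzero because the ramification indices are 2. So the point is a node.

Otherwise both products in G vanish. After reordering, P(t₁) = Q(t₂) = 0, and so P(t₂) ≠ 0. If P(t₃) ≠ 0, then

$$\partial G/\partial t_1=P'(t_1)P(t_2)P(t_3)\ne0,$$

and S is smooth at the point. If P(t₃) = 0, write the equation as f(t₁)f(t₃) = 1/f(t₂). In suitable local coordinates this is u₁u₃ = u₂ᵐ, where m ∈ {1, 2} is the order of the pole t₂. The point is smooth if m = 1 and a node if m = 2. ∎

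*Proof of Theorem A.* View P³ as the space of binary cubics. Let π: (P¹)³ → P³ send a triple to the cubic with these roots. Up to sign, G is the pullback of

$$F(c)=\mathrm{Res}(P,c)-\mathrm{Res}(Q,c),$$

a form of degree d in the coefficients of the cubic c. Let X = {F = 0}, so that X = π(S). For t ∈ S there are three cases.

- If S is smooth at t, then X is smooth at π(t) by the chain rule.
- If t is a node with three distinct entries, then π is a local isomorphism at t, so π(t) is a node.
- If t is a node with a repeated entry, then dπ has a kernel at t. If π(t) were singular on X, the Hessian of G at t would be the pullback under dπ of the Hessian of F, hence degenerate. So X is smooth at π(t).

Thus X is nodal, and its nodes correspond to the three-element subsets of P¹ of the two types in Lemma 2.2.

There are $\binom d2a$ subsets of type 2. Three cube roots of unity have product 1 exactly when they are all different or all equal. So there are $ab^2+\binom a3+2\binom b3$ subsets of type 1. The total is N(d), and its leading coefficient is 1/4 + 1/8 + 1/16 = 7/16. ∎

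To compare with Ch(d), use ⌈(d−1)(d−2)/3⌉ ≤ (d²−3d+3)/3. This gives

$$N(d)-\mathrm{Ch}(d)\ \ge\ \begin{cases} b(b-1)(b-4)/6 & d\text{ odd},\\ b(b^2-4b+1)/6 & d\text{ even},\end{cases}$$

which is positive for d ≥ 10.

## 3. Characteristic two: proof of Theorem B

The cases d ≤ 2 are trivial, so let d ≥ 3. Put

$$e=d-1,\qquad c=e^2-e+1,\qquad m=\lceil e^3/2\rceil .$$

Thus 2m = e³ for odd d, and 2m = e³ + 1 = dc for even d.

Let X = {F = 0} be a normal surface of degree d with ν singular points. Write Fᵢ = ∂F/∂xᵢ. Define the schemes

$$B=V(F_0,F_1,F_2,F_3),\qquad Z=B\cap X .$$

The scheme Z is finite. In an affine chart where X has equation f(x,y,z) = 0, it is V(f, f_x, f_y, f_z). Euler's identity gives:

- for odd d, F = ΣxᵢFᵢ and B = Z;
- for even d, ΣxᵢFᵢ = 0 and locally B = V(f_x, f_y, f_z). Here dim B ≤ 1, because B ∩ X is finite.

### 3.1. Two lemmas

**Lemma 3.1.** At a singular point P, the scheme Z has length at least 2, and it has length 2 at a node.

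If the length is 2, then in suitable affine coordinates centred at P the quadratic part of f is xy + λz², and Γ = V(f_x, f_y) is a smooth curve near P. If in addition f_z vanishes on Γ near P, then P is a node.

*Proof.* The Hessian at P is an alternating 3×3 matrix, so it has rank 0 or 2. Its kernel is the tangent space of Z. So the length is at least 2, and at least 4 if the rank is 0.

If the rank is 2, the quadratic part can be written xy + λz², and P is a node exactly when λ ≠ 0. The curve Γ is then smooth with parameter z, and f = λz² + O(z³) on Γ. We have Z ⊂ Γ ∩ X, with equality near P if f_z vanishes on Γ. The remaining claims follow. ∎

**Lemma 3.2.** Let R be K[x₁,x₂,x₃] or K[x₀,x₁,x₂,x₃]. Let I = (G₁,G₂,G₃), where the Gᵢ are forms of degree e with x₁G₁ + x₂G₂ + x₃G₃ = 0. If I has height at least 2, then R/I is Cohen–Macaulay of codimension 2 and degree c.

*Proof.* By exactness of the Koszul complex, the Gᵢ are the 2×2 minors of a matrix with rows (x₁,x₂,x₃) and (v₁,v₂,v₃), where deg vᵢ = e − 1. The Hilbert–Burch theorem [Ei, Theorem 20.15] gives the resolution

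$$0\to R(-e-1)\oplus R(-2e+1)\to R(-e)^3\to I\to0 .$$

So R/I is Cohen–Macaulay of codimension 2 and degree ((e+1)² + (2e−1)² − 3e²)/2 = c. ∎

### 3.2. Strange surfaces

**Proposition 3.3.** If X is strange, then Z has length 2m, and ν = m if and only if X is nodal. If moreover d is even, then B has pure dimension 1.

*Proof.* Choose coordinates with F₀ = 0. For odd d, Z = V(F₁,F₂,F₃) is a complete intersection of length e³. For even d, Lemma 3.2 shows that B is a Cohen–Macaulay curve of degree c, so Z = B ∩ X has length dc. In both cases the length is 2m. By Lemma 3.1, a nodal X has ν = m.

Conversely, suppose ν = m. Then Z has length 2 at every singular point P. We check the last condition of Lemma 3.1.

If d is even, then B ⊂ Γ and B has dimension 1 at P. So f_z vanishes on Γ near P.

If d is odd, then P ≠ (1:0:0:0), because the equation in the chart x₀ = 1 has only terms of odd degree. So we may work in a chart xᵢ = 1 with i ≠ 0. There the constant vector field ∂/∂x₀ kills f, and hence kills xy + λz². It is therefore a multiple of ∂/∂z, and f_z = 0. ∎

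**Proposition 3.4.** There is a strange surface of degree d with exactly m singular points.

*Proof.* For even d we extend the quartic examples of [CS, §3]. Let

$$F=A+G^2,\qquad A=x_1^ex_2+x_2^ex_3+x_3^ex_1,$$

where G(x₀,…,x₃) is a general form of degree d/2. Then F₀ = 0.

The partials of A have no common zero in P² with a vanishing coordinate. Elsewhere they vanish exactly when the three monomials of A are equal. This gives the c points (ζᵉ : ζ : 1) with ζᶜ = 1, which are distinct because c is odd.

So B is supported on c lines through (1:0:0:0). On each line A restricts to a square, so F restricts to the square of a general binary form of degree d/2. Hence X has exactly cd/2 singular points.

For odd d, let

$$F=x_2^d+x_3^d+x_1^{d-2}x_2x_3+x_1\,G(x_0,x_1)^2,$$

where G is a general binary form of degree e/2. Then F₀ = 0, and there is no singular point with x₁ = 0. In the chart x₁ = 1 the singular points are given by

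$$x_3=x_2^e,\qquad x_2^{e^2}=x_2,\qquad G(x_0,1)^2=x_2x_3 .$$

Since e is even, the first two equations have e² distinct solutions. Each gives e/2 values of x₀. ∎

### 3.3. The upper bound

**Proposition 3.5.** We have ν ≤ m. If ν = m, then X is strange.

*Proof for odd d.* Since B = Z is finite, three general linear combinations of the Fᵢ define a complete intersection of length e³ containing Z. So 2ν ≤ e³ by Lemma 3.1.

If equality holds, Z is this complete intersection. Its ideal is saturated, so all four Fᵢ lie in the span of the three combinations. ∎

*Proof for even d.* Let C be the reduced union of the curves in B. Let ν₀ be the number of singular points of X that are isolated points of B.

**Step 1: points on C.** A local equation f of X satisfies df = 0 along C. So its pullback to the normalization of any component of C has only zeros of even order. No component of C lies in X. Hence X meets C in at most (d/2)·deg C points, and

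$$2\nu\le d\deg C+2\nu_0. \tag{2}$$

**Step 2: the polar map of P³.** Let Y be the normalized blow-up of P³ along the scheme B. Write the exceptional Cartier divisor as E₀ + E₁, where E₀ lies over the isolated points of B and E₁ lies over C. Let H be the pullback of a plane, and put

$$M=eH-E_0-E_1,\qquad L=eH-E_1=M+E_0 .$$

The Fᵢ generate O(M) and define a morphism γ from Y to the dual projective space. The divisor L is nef: it has degree 0 on curves contained in E₀, and degree at least that of M on all other curves.

Put t = M³ ≥ 0 and ℓ = E₀³. The number ℓ is the sum of the Hilbert–Samuel multiplicities of B at its isolated points. There B is cut out by three equations, so multiplicity equals length. Lemma 3.1 gives ℓ ≥ 2ν₀.

Since H and L are trivial on E₀, and dim B ≤ 1,

$$L^3=t+\ell,\qquad L^2H=M^2H,\qquad LH^2=MH^2=e .$$

On a general plane, two general combinations of the Fᵢ meet in e² points counted with multiplicity. Of these, M²H lie outside B. Hence M²H ≤ e² − deg C.

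**Step 3: Euler's identity.** The identity ΣxᵢFᵢ = 0 gives a complex on Y,

$$\mathcal O(-H)\xrightarrow{(x_i)}\mathcal O^{4}\xrightarrow{(F_i)}\mathcal O(M).$$

The first map is the inclusion of a subbundle and the second is surjective. So the middle cohomology is a vector bundle of rank 2, with total Chern class (1−H)⁻¹(1+M)⁻¹. Its third Chern class vanishes, which says

$$H^3-H^2M+HM^2-M^3=0 .$$

Therefore

$$M^2H=t+e-1,\qquad \deg C\le c-t. \tag{3}$$

In particular 0 ≤ t ≤ c.

**Step 4: the case t ≥ 1.** Nef divisors on an integral projective threefold satisfy (L³)(LH²) ≤ (L²H)². This Hodge index inequality holds in every characteristic [La, §1.6.A]. It gives

$$e(t+\ell)\le(t+e-1)^2=e(dt-1)+(t-1)(t-c)\le e(dt-1).$$

So ℓ ≤ et − 1. By (2) and (3),

$$2\nu\le d(c-t)+et-1=dc-t-1<2m .$$

**Step 5: the case t = 0.** Now γ(Y) is irreducible of dimension at most 2.

Suppose B had an isolated point P. The fibre of Y over P has dimension 2, and γ is finite on it, because Y is finite over the graph of the polar map. By Euler's identity, γ maps this fibre into the plane dual to P. So γ(Y) is that plane, and X is strange. Then B has no isolated point by Proposition 3.3, a contradiction.

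Thus ν₀ = 0, and 2ν ≤ d·deg C ≤ dc = 2m.

**Step 6: equality.** If ν = m, then t = 0 and deg C = c. Choose general coordinates. Then the plane Π = {x₀ = 0} meets B in exactly c points, all on C, and (1:0:0:0) ∉ γ(Y).

Let I ⊂ K[x₁,x₂,x₃] be generated by the restrictions of F₁, F₂, F₃ to Π. A zero of I outside B would map to (1:0:0:0) under γ. So the zero set of I consists of these c points. By Lemma 3.2, I is saturated of degree c. It is therefore the full homogeneous ideal of the c reduced points.

The restriction of F₀ to Π thus lies in I. So there are constants αᵢ such that x₀ divides

$$G=F_0-\alpha_1F_1-\alpha_2F_2-\alpha_3F_3 .$$

Suppose G ≠ 0, and write G = x₀ʲG′ with j ≥ 1 and x₀ ∤ G′. Since Π contains no component of C, the form G′ vanishes on C. Its restriction to Π is then a nonzero element of I of degree less than e, which is impossible. So G = 0 and X is strange. ∎

*Proof of Theorem B.* Propositions 3.3–3.5 give the value of μ₂(d) = s₂(d) and the description of the extremal surfaces.

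On a normal strange surface, the linear relation among the Fᵢ is unique up to a scalar. Indeed, suppose F₀ = F₁ = 0. For odd d, the scheme Z = V(F₂,F₃) would be infinite. For even d, the identity x₂F₂ = x₃F₃ would make B contain a surface.

For a fixed relation, the admissible forms F make up a vector space of dimension $\sum_{0\le j\le d/2}\binom{d-2j+2}2$. The pairs (relation, surface) thus form a projective bundle over P³. Being nodal is an open condition. So the extremal surfaces are the injective image of a nonempty open subset of this bundle, which gives irreducibility and the dimension. ∎

## 4. Odd characteristic: proof of Theorem C

Let q be a power of the odd prime p. For a vector or matrix x, let $x^{[q]}$ be obtained by raising each entry to the q-th power.

### 4.1. Degree q + 1

The following surfaces are analogous to the Ballico–Hefez nodal plane curves of degree q + 1; see [HS].

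Let ⟨ , ⟩ be a nondegenerate symmetric bilinear form on 𝔽_q⁴ with nonsquare discriminant, and put Q(x) = ⟨x,x⟩. The equation Q(x) = 1 has q³ + q solutions over 𝔽_q. Set

$$F(x)=\langle x,x^{[q]}\rangle-Q(x)^{(q+1)/2}.$$

The gradient of F is $x^{[q]}-Q(x)^{(q-1)/2}x$. It does not vanish at any nonzero x with Q(x) = 0. If we scale x so that Q(x) = 1, the gradient vanishes exactly when x ∈ 𝔽_q⁴, and then F(x) = 0. Identifying x with −x, we find exactly q(q²+1)/2 singular points.

At such a point and for v ∈ x^⊥, we have F(x+v) = −Q(v)/2 plus terms of order at least 3. Since Q is nondegenerate on x^⊥, the point is a node.

For q = 7 this is an octic with 175 nodes. Over ℂ, Miyaoka's bound for octics is 174.

### 4.2. An auxiliary hypersurface

To reach all degrees we pair two maps to a quadric threefold.

Let W = M₂(K) ⊕ K, with quadratic form det A − w² and associated bilinear form ( , ). Its maximal isotropic subspaces have dimension 2. Let 𝒬 be the smooth fourfold of nonzero isotropic vectors. Its tangent space at u is u^⊥.

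The first map is a homogeneous version of the Lang map of SL₂:

$$\Phi\colon M_2(K)\to\mathcal Q\cup\{0\},\qquad \Phi(x)=\big(x^{[q]}\,\mathrm{adj}(x),\ (\det x)^{(q+1)/2}\big).$$

The first component of dΦₓ(v) is $x^{[q]}\mathrm{adj}(v)$. So dΦₓ has rank at least 2 for x ≠ 0, and rank 4 for invertible x. In particular {Φ = 0} has codimension at least 2. Also Φ takes the value u₀ = (I,1) on all of SL₂(𝔽_q).

For the second map, let (V,ω) be a symplectic space of dimension 4. Identify W isometrically with the kernel of ω: Λ²V → K, equipped with the Plücker form. Each vector of 𝒬 then represents a Lagrangian plane in V. For y ∈ V∖{0}, the space U_y = y ∧ y^⊥ is a maximal isotropic subspace of W.

Let 𝒯 be the 6-dimensional space of endomorphisms T of V with ω(Tv,v) = 0 for all v. Put

$$\Psi\colon V\times\mathcal T\to\mathcal Q\cup\{0\},\qquad \Psi(y,T)=y\wedge Ty .$$

For y ≠ 0, the map T ↦ Ψ(y,T) is a linear surjection onto U_y.

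The map Ψ is Sp(V)-equivariant. Since p is odd, 𝔰𝔭(V) ≅ 𝔰𝔬(W), and 𝔰𝔬(W)u = u^⊥ for u ∈ 𝒬. So Ψ is a smooth morphism to 𝒬 wherever it is nonzero.

On 𝔸¹⁴ = M₂(K) × V × 𝒯 define

$$\mathcal F(x,y,T)=\big(\Phi(x),\Psi(y,T)\big).$$

Let Σ be the locus where Φ and Ψ are both nonzero and proportional. It is smooth of codimension 3, because Ψ is smooth there.

**Lemma 4.1.** Along Σ, both ℱ and dℱ vanish, and the Hessian of ℱ has rank at least 3. The remaining singular points of {ℱ = 0} form a set R of codimension at least 4.

*Proof.* The vanishing on Σ holds because the tangent space of 𝒬 at u is u^⊥.

Fix x and put u = Φ(x). Then ℱ is the pullback, by the smooth map Ψ, of the function (u, ·) on 𝒬. At a nonzero multiple of u, the Hessian of this function is a nonzero multiple of the quadratic form restricted to u^⊥. That form has rank 3.

Now consider any singular point of {ℱ = 0}. The loci x = 0 and y = 0 have codimension 4, so assume x, y ≠ 0.

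*Case Ψ ≠ 0 and Φ ≠ 0.* Differentiating in (y,T) shows that Φ is orthogonal to Ψ^⊥. So the point lies in Σ.

*Case Ψ ≠ 0 and Φ = 0.* The condition Φ = 0 has codimension at least 2 in x. Differentiating in x puts Ψ in (im dΦₓ)^⊥. This subspace has dimension at most 3, so it meets 𝒬 in dimension at most 2. That is a condition of codimension at least 2 on (y,T).

*Case Ψ = 0.* This condition has codimension 2 in T. Differentiating in T shows that Φ is orthogonal to U_y. Since Φ is isotropic, Φ ∈ U_y. So either Φ(x) = 0, or y lies in the plane represented by Φ(x). Each alternative has codimension at least 2 in (x,y). ∎

### 4.3. All degrees

**Proposition 4.2.** For all k, r ≥ 1 there is a nodal surface of degree k(q+1) + r + 2 with at least k³q(q²−1)/2 nodes.

*Proof.* Let 𝒢 be the vector space of triples g = (x,y,T) whose entries are forms on P³ of degrees k, 1 and r respectively. Then ℱ∘g is a form of degree k(q+1) + r + 2. Let X_g be its zero scheme.

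**A general X_g is nodal.** Fix P ∈ P³ and an affine chart containing it. The linear map sending g to its 1-jet at P is surjective. If P is a singular point of X_g and not a node, then one of the following holds:

- g(P) ∈ R;
- g(P) is a smooth point of {ℱ = 0}, and dℱ∘dg_P = 0;
- g(P) ∈ Σ, and the pullback of the Hessian of ℱ by dg_P is degenerate.

By Lemma 4.1, these conditions on the jet have codimension at least 4, 1+3 and 3+1 respectively. Since P varies in dimension 3, a general g satisfies none of them at any point. So X_g is nodal, and every point of g⁻¹(Σ) is a node.

**Counting nodes.** The incidence variety ℐ = {(P,g) : g(P) ∈ Σ} is smooth of dimension dim 𝒢. So ℐ → 𝒢 is étale at every reduced isolated point of a fibre. The number of points in the fibres of a separated étale morphism of finite type is lower semicontinuous. It therefore suffices to find one g for which g⁻¹(Σ) has at least k³q(q²−1)/2 reduced isolated points.

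The rational map [Φ]: P(M₂) ⇢ P(𝒬) is étale where det ≠ 0, since there dΦₓ is injective and dΦₓ(x) = Φ(x). Its fibre over [u₀] contains the q(q²−1)/2 points of PSL₂(𝔽_q).

Four general forms of degree k define a finite morphism x: P³ → P(M₂) of degree k³. It is generically étale, since its 1-jet at a given point is general. After composing with a general projective transformation, we may assume that it is étale over PSL₂(𝔽_q).

Choose y₀, T₀ with Ψ(y₀,T₀) = u₀, and a general linear form λ. Put g = (x, λy₀, λʳT₀). Away from {λ = 0}, the scheme g⁻¹(Σ) is the fibre of [Φ]∘x over [u₀]. It contains the k³q(q²−1)/2 preimages of PSL₂(𝔽_q) as reduced isolated points. ∎

*Proof of Theorem C.* The statement about degree q + 1 was proved in §4.1.

Given d, choose a power q of p with √d ≤ q < p√d. Put

$$k=\Big\lfloor\frac{d-3}{q+1}\Big\rfloor,\qquad r=d-2-k(q+1)\ge1 .$$

Then k ≤ √d, and

$$k(q-1)=k(q+1)-2k\ \ge\ d-3-q-2\sqrt d\ \ge\ d-(p+2)\sqrt d-3 .$$

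If k = 0, the claimed bound is nonpositive. Otherwise Proposition 4.2 gives

$$\mu_p(d)\ \ge\ \tfrac12k^3q(q^2-1)\ \ge\ \tfrac12\big(k(q-1)\big)^3,$$

and the bound follows. ∎
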